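\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{\ket{#1}\bra{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\poly}{poly}

\title{\textbf{A counterexample to the generalized area law on a line,\\ and the limits of such counterexamples}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aharonov, Harrow, Landau, Nagaj, Szegedy and Vazirani refuted the generalized area law with a Hamiltonian of polynomial degree, and asked whether constant degree is possible. We give a nearest-neighbor chain of projectors on $d$-dimensional particles, with gap at least $1/2$, whose unique ground state has entanglement $\Omega(\log^2 d)$ across one edge. Thus the law $S(A)\le C|\partial A|\log d$ fails already at degree two. A variant has unbounded entanglement across a bridge of $\Omega(\log d)$ such particles. Both constructions are optimal among locally gapped frustration-free chains, by an area law that we prove for this class on lattices of every dimension. Finally, we show that $d$ has to grow: at bounded degree, dimension and interaction strength, a unique gapped ground state has bounded entanglement across a single edge.
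\end{abstract}

\section{Introduction}

Place particles of dimension at most $d$ on the vertices of a graph, and a Hamiltonian term of norm at most $1$ on each edge. Suppose that the ground state is unique and the spectral gap is constant. We study two questions raised by the work of Aharonov et al.~\cite{AHLNSV}.

\begin{enumerate}
\item \emph{Can the generalized area law fail at constant degree?} The law allows each edge leaving a set $A$ a constant number of particles' worth of entanglement:
\begin{equation}\label{eq:law}
S(A)\le C\,|\partial A|\log d .
\end{equation}
The counterexample of \cite{AHLNSV} has $n$ particles and entropy $n^c$ across a single edge, but it needs polynomial degree or polynomially strong terms. The four-particle example in the same paper has degree two and terms of norm one. However, its entropy is only the logarithm of its largest dimension, so it satisfies \eqref{eq:law}. For chains, the general upper bound is $O(\log^3 d)$ \cite{AKLV}, and we know of no earlier example exceeding $O(\log d)$. Table~\ref{tab} compares the constructions.

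\item \emph{How long a bridge can carry unbounded entanglement?} Join two particles of arbitrary dimension by a chain of $s$ particles of dimension $d$. With two qutrits in the middle, the entanglement can be unbounded \cite{AHLNSV}. Once $s$ is a large multiple of $\log^2d$, it cannot \cite{AKLV}. The range in between was posed as an open problem in \cite{AHLNSV}.
\end{enumerate}

\begin{table}[h]
\centering
\begin{tabular}{@{}lllll@{}}
\toprule
reference & degree & norm of terms & largest dimension $d$ & entropy across one edge\\
\midrule
\cite{AHLNSV}, four particles & $2$ & $1$ & arbitrary & $\log d$\\
\cite{AHLNSV}, chain & $2$ & $\poly(n)$ & $O(1)$ & $\Omega(n^c)$\\
\cite{AHLNSV}, main example & $\poly(n)$ & $O(1)$ & $O(1)$ & $\Omega(n^c)$\\
\cite{ABHHT}, rescaled & $2$ & $O(n^2)$ & $O(1)$ & $\Theta(n)$\\
Theorem~\ref{thm:line} & $2$ & $1$ & $2^{\Theta(n)}$ & $\Theta(n\log d)=\Theta(\log^2d)$\\
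Theorem~\ref{thm:nogo} & $O(1)$ & $O(1)$ & $O(1)$ & always $O(1)$\\
\bottomrule
\end{tabular}
\caption{Entanglement across a one-edge cut for $n$ particles with a constant gap.}\label{tab}
\end{table}

\subsection{Main idea and results}

Each of $N$ particles stores a rank-one idempotent $N\times N$ matrix over a fixed finite field. A local term checks that two neighbors hold orthogonal idempotents, and re-splits their sum in all possible ways. The ground state is then the superposition of all ways to split the identity matrix into $N$ pieces. One particle holds $O(N)$ qubits. The sum of the left half, however, is a matrix with $\Omega(N^2)$ bits of entropy, and the right half determines it.

The gap is constant because violations spread. If two distant particles are not orthogonal, then re-splitting one of them with a neighbor usually passes the defect to \emph{both} new pieces. Section~\ref{sec:line} makes this precise by a calculation on three particles, and obtains a volume law on a gapped chain (Theorem~\ref{thm:line}).

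In Section~\ref{sec:bridge} we close the chain into a ring, and let two opposite bonds control unitaries on two large particles. This gives unbounded entanglement across a bridge of length $\Omega(\log d)$ (Theorem~\ref{thm:bridge}).

Both Hamiltonians are frustration-free, and every partial sum of their terms is gapped. For such Hamiltonians on a $\nu$-dimensional lattice, Section~\ref{sec:upper} proves $S(A)=O(|\partial A|\log^{\nu+1}d)$, where only the particles within distance $O(\log d)$ of the cut need to have dimension at most $d$ (Theorem~\ref{thm:upper}). For $\nu=1$ this matches both constructions. For fixed $d$ it is an area law in every dimension, which answers a question of Anshu, Arad and Gosset \cite{AAG}.

Our particles grow with the system, and this is unavoidable. Section~\ref{sec:nogo} shows that bounded degree, dimension and cut size force bounded entropy (Theorem~\ref{thm:nogo}). This result allows frustration and uses only the gap of the full Hamiltonian. In particular, the degree of the main example of \cite{AHLNSV} cannot be made constant while keeping its other properties.

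\medskip
\noindent\emph{Notation:} Logarithms are base two, and $\partial A$ is the set of edges leaving $A$. If $\lambda_1\ge\lambda_2\ge\cdots$ are the Schmidt coefficients of the ground state across $A$, then $S(A)=-\sum_i\lambda_i^2\log\lambda_i^2$. This is at most the R\'enyi entropy $S_{1/2}(A)=2\log\sum_i\lambda_i$.

\section{Angles between projectors}

A sum of projectors is \emph{frustration-free} if it has a nonzero kernel. It has \emph{local gap} $\gamma$ if every nonzero eigenvalue of every partial sum of its terms is at least $\gamma$. For orthogonal projectors $P,Q$, let $P\wedge Q$ project onto the intersection of their ranges, and put
\[
c(P,Q)=\|PQ-P\wedge Q\|.
\]
The following facts are standard. Part (b) is the gap criterion of \cite{FNW}.

\begin{lemma}\label{lem:angle}
(a) $c(P,Q)=c(Q,P)=c(1-P,1-Q)$.

(b) Suppose that each of the projectors $h_i$ commutes with all but at most two others, and that $c(h_i,h_j)\le1/4$ for each noncommuting pair. Then $\sum_ih_i$ has local gap $1/2$.
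\end{lemma}

\begin{proof}
By Jordan's lemma, the space splits into invariant blocks of dimension one or two. In a two-dimensional block, $P$ and $Q$ project onto lines at an angle $\theta\in(0,\pi/2)$. Each quantity in (a) is the largest such $\cos\theta$, or zero if there are no such blocks.

In that block $P+Q$ has eigenvalues $1\pm\cos\theta$. Hence $(P+Q)^2\ge(1-c(P,Q))(P+Q)$, that is, $PQ+QP\ge-c(P,Q)(P+Q)$. Now expand the square of a partial sum $H'$. Commuting pairs contribute positive operators, so $H'^2\ge H'-2\cdot\frac14H'=\frac12H'$.
\end{proof}

\section{A counterexample on a line}\label{sec:line}

\begin{theorem}\label{thm:line}
For every $N\ge4$ there are $d\le2^{8N}$ and a projector $h$ on $\mathbb C^d\otimes\mathbb C^d$ such that $H=\sum_{i=1}^{N-1}h_{i,i+1}$ is frustration-free, has local gap $1/2$, and has a unique ground state. Every set $A$ of $m$ particles satisfies
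\[
S(A)\ge 8m(N-m)\ge m\Big(1-\frac mN\Big)\log d.
\]
For even $N$, the entropy across the middle edge is therefore at least $\frac N4\log d\ge\frac1{32}\log^2d$.
\end{theorem}

\subsection{Construction of the chain}

Let $\F$ be the field with $q=16$ elements. A particle has one basis state $\ket e$ for each $N\times N$ matrix $e$ over $\F$ with $e^2=e$ and $\rank e=1$. Each such matrix is a column times a row, so $d\le q^{2N}=2^{8N}$.

For idempotents, write $e\perp f$ if $ef=fe=0$. A \emph{frame} of a rank-$m$ idempotent $\mu$ is an ordered tuple of pairwise orthogonal rank-one idempotents $(e_1,\dots,e_m)$ with sum $\mu$. Frames of $\mu$ correspond to ordered decompositions of $\im\mu$ into a direct sum of lines: $e_i$ projects onto the $i$th line, along $\ker\mu$ and the other lines. In particular, a rank-two idempotent has $q(q+1)$ frames.

Let $\ket\mu$ be the normalized uniform superposition of the frames of $\mu$, a state of $m$ particles. Distinct idempotents of rank $m$ give orthogonal states. Define
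\[
\Pi=\sum_{\mu^2=\mu,\ \rank\mu=2}\proj\mu,\qquad h=1-\Pi.
\]
A \emph{move} on the bond $(i,i+1)$ replaces an orthogonal pair $(e_i,e_{i+1})$ by another frame of $e_i+e_{i+1}$. A vector is annihilated by $h_{i,i+1}$ exactly when its amplitudes vanish unless $e_i\perp e_{i+1}$, and are unchanged by moves on this bond.

\subsection{The ground state obeys a volume law}

\begin{lemma}\label{lem:unique}
Any two frames of the identity matrix $I$ are connected by moves. The kernel of $H$ is spanned by $\ket I$.
\end{lemma}

\begin{proof}
Every frame of $I$ comes from the columns of an invertible matrix. An invertible operation on two adjacent columns induces a move, and these operations generate $\mathrm{GL}_N(\F)$. This proves the first claim.

Clearly $H\ket I=0$. Conversely, take any vector in the kernel. Exchanging two neighbors is a move, so its support is closed under all permutations of the particles. Neighbors are orthogonal throughout the support, and hence all pairs are. So the support consists of frames of $I$, and connectivity makes the amplitude constant.
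\end{proof}

\begin{lemma}\label{lem:entropy}
In the state $\ket I$, any $m$ particles have entropy at least $2m(N-m)\log q$.
\end{lemma}

\begin{proof}
The state is symmetric, so take the first $m$ particles. Grouping frames by $\mu=e_1+\dots+e_m$ gives
\[
\ket I\ \propto\sum_{\mu^2=\mu,\ \rank\mu=m}\ket\mu\ket{I-\mu}.
\]
This is a Schmidt decomposition with equal coefficients. There are at least $q^{m(N-m)}$ choices for $\im\mu$, and then exactly $q^{m(N-m)}$ choices for the complement $\ker\mu$.
\end{proof}

\subsection{The gap is constant}

\begin{lemma}\label{lem:three}
On three particles, $c(\Pi_{12},\Pi_{23})\le q^{-1/2}=1/4$.
\end{lemma}

\begin{proof}
The two ranges have orthonormal bases $\{\ket\mu\ket{e_3}\}$ and $\{\ket{e_1}\ket{\mu'}\}$. Form a bipartite graph on these bases, with an edge from $(e_1+e_2,e_3)$ to $(e_1,e_2+e_3)$ whenever $e_1\perp e_2$ and $e_2\perp e_3$. The matrix of inner products between the bases is the bipartite adjacency matrix divided by $q(q+1)$. We must bound its singular values other than $1$.

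Call a vertex \emph{good} if its two idempotents are orthogonal, and \emph{bad} otherwise. Each endpoint of an edge is good exactly when $e_1\perp e_3$. So no edge joins a good vertex to a bad one, and we treat the two parts separately.

Consider the edges at a bad vertex $(\mu,e_3)$. If $e_3\mu\ne0$, then $\im e_2$ must be the line $\im\mu\cap\ker e_3$. If $\mu e_3\neq0$, then $\mu e_3=e_1e_3$ forces $\im e_1=\im(\mu e_3)$. In either case one line of the frame $(e_1,e_2)$ is fixed, so the degree is at most $q$. The same holds on the other side. The bad part thus has singular values at most $1/(q+1)$.

The good part splits according to the rank-three idempotent $T=e_1+e_2+e_3$. Fix $T$. The vertices on each side are labeled by the rank-one idempotents of the three-dimensional space $\im T$, and adjacency means orthogonality. This graph is $q(q+1)$-regular, so its top normalized singular value is $1$.

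In the projective plane of $\im T$, a rank-one idempotent is a point $x$ (its image) together with a line $\ell\not\ni x$ (its kernel). Two pairs $(x,\ell)$ and $(x',\ell')$ are orthogonal exactly when $x\in\ell'$ and $x'\in\ell$. The adjacency matrix is therefore a submatrix of $B\otimes B^{\mathsf T}$, where $B$ is the point--line incidence matrix. Since $BB^{\mathsf T}$ is $q$ times the identity plus the all-ones matrix, $B$ has singular values $q+1$ (once) and $\sqrt q$. Deleting rows and columns does not increase the second singular value. After normalization, it is at most
\[
\frac{(q+1)\sqrt q}{q(q+1)}=q^{-1/2}.\qedhere
\]
\end{proof}

Lemmas~\ref{lem:angle} and \ref{lem:three} give local gap $1/2$. Together with Lemmas~\ref{lem:unique} and \ref{lem:entropy}, this proves Theorem~\ref{thm:line}.

\section{Unbounded entanglement across a long bridge}\label{sec:bridge}

\begin{theorem}\label{thm:bridge}
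For every $s\ge2$ there are arbitrarily large $D$ for which the following holds. Two particles of dimension $D$, joined by a chain of $s$ particles of dimension $d\le2^{32s}$, carry a frustration-free sum of nearest-neighbor projectors with local gap $1/4$. Its ground state is unique and has entropy at least $\log D$ across every edge.
\end{theorem}

\subsection{Construction of the bridge}

Take $N=2s$ particles as in Section~\ref{sec:line}, and arrange them in a ring. Let $\K=\F[\tau]$ be any proper finite field extension of $\F$. The group $\mathrm{GL}_N(\K)$ permutes the lines of $\K^N$. Let $\pi$ be the resulting unitary representation on complex functions with sum zero, and let $D$ be its dimension, which grows with $|\K|$. Since $\mathrm{SL}_N(\K)$ acts $2$-transitively on lines, $\pi$ is irreducible on this subgroup.

For an idempotent $\mu$ over $\F$, put
\[
u(\mu)=\pi\big(I+(\tau-1)\mu\big).
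\]
Then $u(\mu+\mu')=u(\mu)u(\mu')$ whenever $\mu\perp\mu'$. Add two $D$-dimensional particles $L$ and $R$, and define controlled unitaries
\[
C_i^L=\sum_e\proj e_i\otimes u(e)_L,\qquad C_i^R=\sum_e\proj e_i\otimes u(e)^{\mathsf T}_R .
\]
Each bond of the ring gets the term $h$, except for $(N,1)$ and $(s,s+1)$, which get
\[
h^L=C_1^L\,h_{N,1}\,(C_1^L)^\dagger,\qquad h^R=C_s^R\,h_{s,s+1}\,(C_s^R)^\dagger .
\]

\subsection{The ring is gapped and has a unique ground state}

\begin{lemma}
The ring Hamiltonian has local gap $1/2$.
\end{lemma}

\begin{proof}
Terms on nonadjacent bonds have disjoint supports. Conjugation by $C_1^L$ sends the pair $(h_{N-1,N},h_{N,1})$ to $(h_{N-1,N},h^L)$. The unitary $C_1^LC_2^L$ acts as $1\otimes u(\mu)$ on the span of the frames of each rank-two $\mu$, so it commutes with $h_{1,2}$. Conjugation by it sends $(h_{N,1},h_{1,2})$ to $(h^L,h_{1,2})$. The two pairs involving $h^R$ are handled in the same way, by $C^R_s$ and $C^R_sC^R_{s-1}$. So Lemma~\ref{lem:three} applies to every adjacent pair, and Lemma~\ref{lem:angle} gives the gap.
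\end{proof}

As in \cite{AHLNSV}, write vectors of $L\otimes R$ as $D\times D$ matrices. A state of the whole system is then a matrix-valued function $f(e_1,\dots,e_N)$. The unitaries $C_i^L$ and $C_i^R$ multiply $f$ by $u(e_i)$ on the left and on the right, respectively.

\begin{lemma}\label{lem:ring}
Up to a scalar, the only zero-energy state has $f=u(e_1+\dots+e_s)$ on frames of $I$, and $f=0$ elsewhere.
\end{lemma}

\begin{proof}
In a zero-energy state, each move multiplies $f$ by a unitary. As in Lemma~\ref{lem:unique}, it follows that $f$ is supported on frames of $I$. On such a frame, put
\[
\mu=e_1+\dots+e_s,\qquad X=u(\mu)^{-1}f,\qquad Y=fu(\mu)^{-1}.
\]
Moves on ordinary bonds fix $\mu$, so their terms require $X$, or equivalently $Y$, to be unchanged. The term $h^L$ requires moves on $(N,1)$ to preserve $u(e_1)^{-1}f$. These moves fix $\mu-e_1$, so the requirement is that they preserve $X$. Likewise, $h^R$ requires moves on $(s,s+1)$ to preserve $Y$.

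The ring with one bond removed is a path. By Lemma~\ref{lem:unique}, zero energy is therefore equivalent to $X$ and $Y$ both being constant. The choice $X=Y=1$ gives the stated solution.

For any solution, $u(\mu)Xu(\mu)^{-1}=Y$ for all idempotents $\mu$ of rank $s$. So $X$ commutes with every $u(\mu)^{-1}u(\mu')$. Given $i\ne j$ and $a\in\F$, take $\mu$ diagonal with $\mu_{ii}=1$ and $\mu_{jj}=0$, and take $\mu'=\mu+aE_{ij}$, where $E_{ij}$ is a matrix unit. Then $\mu'$ is an idempotent of rank $s$, and
\[
u(\mu)^{-1}u(\mu')=\pi(I+a\theta E_{ij}),\qquad\theta=1-\tau^{-1}.
\]
For distinct $i,j,k$, the group commutator of $I+xE_{ij}$ and $I+yE_{jk}$ is $I+xyE_{ik}$. The matrices $I+a\theta E_{ij}$ thus generate every $I+xE_{ij}$ with $x\in\theta\,\F[\theta]=\K$, and hence all of $\mathrm{SL}_N(\K)$. By Schur's lemma, $X$ is a scalar.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bridge}]
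Fold the ring, letting bridge particle $j$ consist of ring particles $j$ and $N+1-j$. Its dimension is at most $2^{16N}=2^{32s}$. Now $h^L$ joins $L$ to bridge particle $1$, and $h^R$ joins bridge particle $s$ to $R$. Consecutive bridge particles are joined by two commuting terms. Replace these by the projector $1-\Pi\otimes\Pi$, which has the same kernel as their sum and is at least half of it. The local gap is then at least $1/4$.

The ground state has $f=u(e_1)\cdots u(e_s)$. Cut the chain with $j$ bridge particles on the left, where $0\le j\le s$. The left side can undo the first $j$ factors using the $C_i^L$, and the right side can undo the others using the $C_i^R$. This leaves $\ket I$ tensored with a maximally entangled state of $L\otimes R$, whose entropy across the cut is at least $\log D$.
\end{proof}

\section{A matching area law for locally gapped systems}\label{sec:upper}

Let $\Lambda\subset\mathbb Z^\nu$ be a finite box, with a projector $h_e$ on each lattice edge $e$. Distances in this section are in the $\ell^\infty$ norm.

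\begin{theorem}\label{thm:upper}
For every $\nu\ge1$ and $\gamma>0$ there is a constant $C$ with the following property. Let $H=\sum_eh_e$ be frustration-free, with local gap $\gamma$ and a unique ground state $\ket\Omega$. Let $A\subset\Lambda$ and $d\ge2$, and suppose that all particles within distance $C\log d$ of $\partial A$ have dimension at most $d$. Then
\[
S(A)\le S_{1/2}(A)\le C\,|\partial A|\,(\log d)^{\nu+1}.
\]
\end{theorem}

For chains in this class, the largest possible entropy is therefore $\Theta(\log^2d)$, and the longest bridge with unbounded entanglement has length $\Theta(\log d)$. (Here $\gamma\le1/4$ is fixed.)

The proof starts from a product state that satisfies every term off the cut, and repairs the remaining terms a few at a time. Each repair slightly disturbs nearby terms, which are repaired recursively. We show that the recursion produces a rapidly convergent sum of products of local operators.

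\subsection{Adding a constraint is almost a local operation}

Tile the lattice by cubes of side $t$, indexed by $x\in\mathbb Z^\nu$. \emph{Cell} $x$ consists of the terms whose lower endpoint lies in cube $x$. It is supported in $tx+[0,t]^\nu$. Cells whose indices are at distance at least $2$ thus have supports at distance at least $t$.

For a set $\Gamma$ of cells, let $V_\Gamma$ be the common kernel of their terms, and let $P_\Gamma$ project onto it. When a cell $x\notin\Gamma$ is given, write $\Gamma_k$ for the cells of $\Gamma$ with index within distance $k$ of $x$. The next lemma is a known consequence of the detectability lemma; compare \cite{KL,AAG}.

\begin{lemma}\label{lem:local}
For every $\eta>0$ there is $t=t(\eta,\nu,\gamma)$ such that $c(P_{\Gamma_1\cup x},P_\Gamma)\le\eta$ for all $\Gamma$ and $x\notin\Gamma$.
\end{lemma}

\begin{proof}
Let $M$ be the product of the projectors $1-h_e$ over the terms of $\Gamma\cup x$, arranged in $2\nu$ layers of disjoint edges. Each term fails to commute with at most $4\nu$ others. The detectability lemma \cite{AAV} states in this setting that
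\[
\|M-P_{\Gamma\cup x}\|^2\le\big(1+\gamma/(4\nu)^2\big)^{-1}.
\]
Choose $m$, depending only on $\eta,\nu,\gamma$, so that $\|M^m-P_{\Gamma\cup x}\|\le\eta$, and take $t>2\nu m$.

In $P_{\Gamma_1\cup x}M^mP_\Gamma$, every factor of $M^m$ outside the light cone of the terms of $x$ can be commuted to the right and absorbed by $P_\Gamma$. The remaining factors lie within distance $2\nu m<t$ of cell $x$. They belong to $\Gamma_1\cup x$ and are absorbed on the left. Hence $P_{\Gamma_1\cup x}P_\Gamma=P_{\Gamma_1\cup x}M^mP_\Gamma$, which is within $\eta$ of $P_{\Gamma\cup x}$.
\end{proof}

Fix $\eta$ so that $2\sqrt\eta\cdot5^{5^\nu}\le1/8$, and fix $t$ accordingly.

\subsection{Exact repairs are cheap}

An \emph{atom} is an operator of norm at most $1$ supported on a sub-box of $\Lambda$ of diameter at most $b=7t$. A \emph{word} $w$ is a product of $|w|\ge0$ atoms. Define
\[
\cost(X)=\inf\Big\{\sum_w|c_w|^{1/2}\,2^{|w|}\ :\ X=\sum_wc_w\,w\Big\},
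\]
where countable sums are allowed. The cost is countably subadditive and submultiplicative, and $\|X\|\le\cost(X)^2$. An operator supported on one such box has cost at most $2\|X\|^{1/2}$. Write $P=\proj\Omega$.

\begin{lemma}\label{lem:repair}
Let $x\notin\Gamma$, and put $g=1-P_{\Gamma_1\cup x}$. There is an operator $Z$ such that
\[
Z=Zg,\qquad PZ=0,\qquad(1-Z)V_\Gamma\subset V_{\Gamma\cup x},\qquad\cost(Z)\le4 .
\]
\end{lemma}

\begin{proof}
We use induction on $|\Gamma|$. Let $y_1,\dots,y_m$ be the cells of $\Gamma_2\setminus\Gamma_1$, so $m\le5^\nu$. Let $\Gamma'$ be $\Gamma$ with these cells removed. For $y\in\Gamma'$, the projector $P_y$ commutes with $g$: either $y\in\Gamma_1$, or the supports are disjoint. Hence $gV_\Gamma\subset V_{\Gamma'}$.

\emph{Repairing the neighbors.} By induction there is an operator $Z_i$ for adding $y_i$ to $\Gamma'\cup\{y_1,\dots,y_{i-1}\}$, a set smaller than $\Gamma$. Put $F=(1-Z_m)\cdots(1-Z_1)$. If $m=0$ then $F=1$, which covers the base case. With $R=P_{\Gamma_3}$, we have
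\[
FV_{\Gamma'}\subset V_\Gamma,\qquad PF=P,\qquad FR=R,\qquad\cost(1-F)\le5^m .
\]
The third relation holds because $Z_i=Z_ig_i$, where $g_i$ involves only cells of $\Gamma_3$, so that $g_iR=0$.

\emph{The damage is small.} Let $Y=(1-R)g-(1-R)\wedge g$. Then $Y=Yg$ and $YR=(1-R)gR$. Lemma~\ref{lem:angle}(a), together with Lemma~\ref{lem:local} applied to $\Gamma_3$, gives $\|Y\|\le\eta$. Both $g$ and $Y$ are supported in a box of diameter $7t$, so $\cost(g)\le2$ and $\cost((1-F)Y)\le1/8$. Define
\[
T=g-(1-F)Y,\qquad U=g(1-F)Y .
\]
Then $T=Tg$, $U=Ug$ and $PT=0$. Also $\cost(T)\le17/8$ and $\cost(U)\le1/4$. For $\psi\in V_\Gamma$ we have $R\psi=\psi$, so
\[
(1-F)g\psi=(1-F)(1-R)g\psi=(1-F)Y\psi .
\]
Therefore $T\psi=Fg\psi\in V_\Gamma$.

\emph{Iterating.} Since $g(1-T)=U=Ug$, we get $g(1-T)^k=U^kg$ for all $k\ge0$. It follows that
\[
1-(1-T)^n=\sum_{k<n}Tg(1-T)^k=\sum_{k<n}TU^k .
\]
Let $Z=\sum_{k\ge0}TU^k$. Then $Z=Zg$, $PZ=0$ and $\cost(Z)\le\frac{17}8\cdot\frac43<4$. The operator $1-Z=\lim_n(1-T)^n$ preserves $V_\Gamma$. Moreover $g(1-Z)=\lim_nU^ng=0$, so its range satisfies the terms of cell $x$.
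\end{proof}

\subsection{Cheap operators create little entanglement}

We now average over parallel cuts, following the idea of \cite{AKLV}. Let $v=(b+1)^\nu$ and $r=\lceil v\log d\rceil$. Let $W_j$ be the set of sites within distance $jb$ of an endpoint of an edge in $\partial A$. For $C$ large enough, all particles of $W_{r+1}$ have dimension at most $d$.

\begin{lemma}\label{lem:rank}
If $\psi$ is a product vector across $A$ and $w$ is a word, then $w\psi$ has Schmidt rank at most $d^{2|W_r|}2^{|w|}$ across $A$.
\end{lemma}

\begin{proof}
Consider the sets $A_j=A\cup W_j$ for $1\le j\le r$. Suppose the box of an atom meets both $A_j$ and its complement. It must meet $W_j$, because a box meeting both $A$ and $\Lambda\setminus A$ contains an edge of $\partial A$. So the box lies in $W_{j+1}$ but not in $W_j$, and this determines $j$.

Hence some $A_j$ is crossed by at most $|w|/r$ atoms of $w$. Each has operator Schmidt rank at most $d^v$. Together they multiply the rank across $A_j$ by at most $d^{v|w|/r}\le2^{|w|}$. Moving the cut from $A$ to $A_j$ at the start, and back at the end, costs a factor of at most $d^{|W_r|}$ each time.
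\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\psi$ be the product of the leading Schmidt vectors of $\Omega$, so $P\psi=\lambda_1\Omega$. A term acting on one side of the cut annihilates all Schmidt vectors on that side. Thus $\psi$ satisfies every cell that contains no edge of $\partial A$.

Add the other cells, at most $|\partial A|$ of them, one at a time using Lemma~\ref{lem:repair}. The product $G$ of the operators $1-Z$ has cost at most $5^{|\partial A|}$. It maps $\psi$ into the ground space and satisfies $PG=P$. Therefore $G\psi=PG\psi=\lambda_1\Omega$.

Let $\sigma(\phi)$ be the sum of the square roots of the Schmidt coefficients of a vector $\phi$. It is subadditive, by the Schatten inequality $\|X+X'\|_p^p\le\|X\|_p^p+\|X'\|_p^p$ for $0<p\le1$ \cite{McC}. For $\|\phi\|\le1$, it is at most the Schmidt rank. Expanding $G$ into words and applying Lemma~\ref{lem:rank} gives
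\[
\sum_i\lambda_i\le\sum_i(\lambda_1\lambda_i)^{1/2}=\sigma(G\psi)\le d^{2|W_r|}\cost(G)\le d^{2|W_r|}\,5^{|\partial A|}.
\]
Since $|W_r|\le2|\partial A|(2rb+1)^\nu$, taking logarithms finishes the proof.
\end{proof}

\section{The particles cannot be made small}\label{sec:nogo}

\begin{theorem}\label{thm:nogo}
For all $k,\Delta,d$ and $\gamma>0$ there is a finite $f(k,\Delta,d,\gamma)$ with the following property. Take any finite graph of degree at most $\Delta$, with particles of dimension at most $d$ and Hermitian edge terms of norm at most $1$. If the ground state is unique and the gap is at least $\gamma$, then $S(A)\le f(k,\Delta,d,\gamma)$ whenever $|\partial A|\le k$.
\end{theorem}

Write $H=H_L+H_R+V$, where $H_L$ acts on $A$, $H_R$ acts on its complement, and $V$ is the sum of the terms on $\partial A$. Add constants so that $H_L$ and $H_R$ have least eigenvalue zero. Since $\|V\|\le k$, the ground energy $E$ lies in $[-k,k]$. Expanding in matrix units writes $V$ as a sum of $J=kd^2$ products $a\otimes a'$ of contractions, each $a$ acting on an endpoint of a cut edge.

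\subsection{The ground state overlaps a product state}

We use the following standard facts \cite[II.9 and IV.3]{Bla}. A $C^*$-algebra $\cB$ is \emph{nuclear} if $\cB\otimes_{\max}\mathcal D=\cB\otimes_{\min}\mathcal D$ for every $C^*$-algebra $\mathcal D$. The closure of an increasing union of finite-dimensional $C^*$-algebras is nuclear. Nuclearity is preserved by quotients, by extensions, and by crossed products with continuous actions of $\mathbb R$.

\begin{lemma}\label{lem:overlap}
The largest Schmidt coefficient $\lambda_1$ is at least a positive constant depending only on $k,\Delta,d,\gamma$.
\end{lemma}

\begin{proof}
Suppose instead that $\lambda_1\to0$ along a sequence of systems indexed by $n$. Take all limits along a fixed free ultrafilter. Let $\cQ_L$ be the $C^*$-algebra of bounded sequences of operators on the left side, modulo sequences whose norms tend to zero. It acts faithfully on the Hilbert space $\cK_L$ built in the same way from bounded sequences of vectors. Define $\cQ_R$ and $\cK_R$ for the right side, and $\cQ$ for the whole system.

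\emph{Step 1: the left side generates a nuclear algebra.} For fixed $r$, the sequences supported within graph distance $r$ of the cut form a finite-dimensional subalgebra of $\cQ_L$, since $k,\Delta,d$ are fixed. Let $\cA$ be the closure of the union over $r$. It is nuclear.

Let $u_t=(e^{itH_L})_n$. By the Lieb--Robinson bound \cite{NS}, a local operator evolved for a fixed time is approximated in norm by local operators, uniformly in $n$. So conjugation by $u_t$ preserves $\cA$. This action of $\mathbb R$ is continuous, because $\|[H_L,a]\|$ is uniformly bounded for each local sequence $a$.

Let $\rho=((1+H_L)^{-1})_n$, and let $\cB\subset\cQ_L$ be generated by $\cA$ and $\rho$. We claim that $\cB$ is nuclear. Let $\cK_0$ be the closure of $\rho\,\cK_L$. For local $a$ we have
\[
a\rho=\rho\,\big(a+[H_L,a]\rho\big),
\]
so $\cK_0$ reduces $\cA$. The operator $\rho$ vanishes on $\cK_0^\perp$ and is injective on $\cK_0$. On $\cK_0$, the operator $\hat H=\rho^{-1}-1$ is thus self-adjoint. It satisfies $u_t=e^{it\hat H}$ there, since $u_t\rho$ is the continuous function $x\mapsto xe^{it(1/x-1)}$ of $\rho$.

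We therefore have a covariant representation of $(\cA,\mathbb R)$ on $\cK_0$. The image of $\cA\rtimes\mathbb R$ is the closed span $\mathcal I$ of the operators $a\varphi(\hat H)$, with $a\in\cA$ and $\varphi\in C_0(\mathbb R)$. Extend these by zero on $\cK_0^\perp$. Each $\varphi(\hat H)$ is then a continuous function of $\rho$, so $\mathcal I$ is an ideal of $\cB$ containing $\rho$. Now $\mathcal I$ is a quotient of $\cA\rtimes\mathbb R$, and $\cB/\mathcal I$ is a quotient of $\cA$. Both are nuclear, and hence so is $\cB$.

\emph{Step 2: the two sides generate the ground projector.} Let $\mathcal C\subset\cQ$ be the $C^*$-algebra generated by $\cB\otimes1$ and $1\otimes\cQ_R$. It contains $V$ and $e^{-H_L}\otimes e^{-H_R}$. By continuous functional calculus it contains $(H_L+H_R+k+1)^{-1}$. A Neumann series in $V$ shows that it contains $(H+k+1)^{-1}$. The ground energies have a limit in $[-k,k]$, and the gaps are at least $\gamma$. So $P=(\proj{\Omega_n})_n$ is a continuous function of this resolvent, and it is a nonzero element of $\mathcal C$.

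\emph{Step 3: product vectors detect $P$.} The natural map $\cB\otimes_{\max}\cQ_R\to\mathcal C$ is onto. Choose a preimage $z\ne0$ of $P$. By nuclearity, the domain acts faithfully on $\cK_L\otimes\cK_R$. So there are unit vectors $\xi,\xi'\in\cK_L$ and $\zeta,\zeta'\in\cK_R$ with
\[
0\ne\langle\xi\otimes\zeta|z|\xi'\otimes\zeta'\rangle=\lim_n\,\langle\xi_n\otimes\zeta_n|\Omega_n\rangle\langle\Omega_n|\xi_n'\otimes\zeta_n'\rangle .
\]
For the equality, note that the matrix element of an elementary tensor is the limit of the matrix elements of its image in $\cQ$. This extends to $z$ by linearity and continuity. The right side has modulus at most $\lim_n\lambda_1^2=0$, a contradiction.
\end{proof}

\subsection{Overlap bounds the entropy}

The remaining step is a filtering argument of the kind used in \cite{AHS,KK}.

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
Let $\|\phi\|_1$ be the sum of the Schmidt coefficients of $\phi$. This norm is preserved by $e^{it(H_L+H_R)}$, and $\|V\phi\|_1\le J\|\phi\|_1$. Let $\psi$ be the product of the leading Schmidt vectors of $\Omega$. The Trotter formula gives $\|e^{itH}\psi\|_1\le e^{J|t|}$.

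The vector $\phi=e^{-\beta(H-E)^2/2}\psi$ is the average of $e^{it(H-E)}\psi$ over a centered Gaussian $t$ of variance $\beta$. Hence
\[
\|\phi\|_1\le2e^{\beta J^2/2},\qquad\|\phi-\lambda_1\Omega\|\le e^{-\beta\gamma^2/2}.
\]
Keeping the top $m$ Schmidt terms changes $\phi$ by at most $\|\phi\|_1/\sqrt m$. Take $\beta=(\ln m)/(J^2+\gamma^2)$ and $\theta=\gamma^2/(J^2+\gamma^2)$. Then $\lambda_1\Omega$ is within $3m^{-\theta/2}$ of a vector of Schmidt rank at most $m$, so
\[
\sum_{i>m}\lambda_i^2\le9\lambda_1^{-2}m^{-\theta}.
\]
Comparison with the distribution $1/(i(i+1))$ gives $S(A)\le\sum_i\lambda_i^2\log(i(i+1))$. Summing by parts,
\[
S(A)\le1+9\lambda_1^{-2}\sum_{m\ge1}m^{-\theta}\log(1+2/m).
\]
The series converges, and Lemma~\ref{lem:overlap} bounds $\lambda_1^{-2}$.
\end{proof}

\section{Discussion, related work and open questions}

\noindent\textbf{What remains of the generalized area law.}
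At constant degree, the entropy across one edge is bounded by a function of $d$, but this function is not $O(\log d)$. We have not settled whether $S(A)=O(|\partial A|)$ holds for \emph{large} cuts when both the degree and $d$ are fixed. Theorem~\ref{thm:nogo} uses compactness and gives no rate in $|\partial A|$. It does show that the cut must grow in any counterexample. For chains with only a global gap, the right exponent of $\log d$ now lies between $2$ and $3$. The critical bridge length for such chains lies between orders $\log d$ and $\log^2d$.

\medskip
\noindent\textbf{Related work.}
The one-dimensional area law is due to Hastings \cite{Has}. The lower bounds of \cite{GH,Ira} fix $d$ and let the gap $\gamma$ close. In that regime Anshu, Balasubramanian, Haferkamp, Harrow and Tan \cite{ABHHT} recently reached entropy $\Theta(\gamma^{-1/2})$. Grouping the particles of such a chain into blocks does not by itself give Theorem~\ref{thm:line}, since $\log d$ grows linearly with the block length.

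The closest predecessor of Theorem~\ref{thm:upper} is \cite{AAG}, which proves a bound $|\partial A|^{1+o(1)}$ for straight cuts of locally gapped frustration-free systems in two dimensions. That paper expands products of projectors in geometric series, and predicts that approximations of linear degree would give an area law in higher dimensions. Lemma~\ref{lem:repair} supplies an expansion that serves this purpose. A recent preprint \cite{OAI} presents a two-dimensional von Neumann area law from the global gap alone, at fixed $d$. Theorem~\ref{thm:upper} has stronger hypotheses, but it covers every dimension and the R\'enyi entropy $S_{1/2}$. Kuwahara \cite{Kuw} has shown that a global gap alone does not give an area law for $S_{1/2}$ when $\nu\ge2$.

\medskip
\noindent\textbf{Origins of the techniques.}
Using the angle $q^{-1/2}$ of a projective plane to obtain a global gap is familiar from buildings and high-dimensional expanders \cite{DJ,KO}. Small particles that control unitaries on two large ones come from \cite{AHLNSV}. In Theorem~\ref{thm:bridge} the gap comes from the bridge, so no quantum expander is needed as an input. The recursion in Lemma~\ref{lem:repair} is modeled on Moser's proof of the local lemma \cite{Mos}; Gily\'en and Sattath \cite{GS} gave a noncommuting version of that algorithm under a local gap. Lemma~\ref{lem:overlap} rests on the conflict between expansion and uniqueness of $C^*$-tensor norms, which goes back to work such as \cite{JP}. A quantitative form of this lemma would be a natural next step toward the case of large cuts.

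\end{document}
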